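# Gaussian charge fluctuations for Coulomb gases at every temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove central and local limit theorems for the number of particles of the planar Coulomb gas in a large disk, at every inverse temperature $\beta>0$. Martin and Yalcin derived the Gaussian law in 1980 from clustering hypotheses which are expected to fail at low temperature. We need no such hypothesis. For every infinite volume limit point, the number of particles in a disk of radius $R$ is close in total variation to a discretised Gaussian of variance $\sigma^2R$, where $\sigma>0$ depends only on the ergodic component. Finite gases obey a self-normalised version at all scales up to the macroscopic one: for disks on the torus, and for most positions of any convex or smooth set under a general confining potential. In dimension three, stationary limit points obey the Gaussian law conditionally on the tail $\sigma$-field. The proofs rest on a transfer principle that turns variance bounds for smooth kernels into Gaussian limits for indicators.

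**Keywords:** Coulomb gases, point processes, hyperuniformity, central limit theorem, local limit theorem.

**MSC classification:** 60G55, 60F05, 82B05, 60K35.

## 1. Introduction

Let $\mathsf X$ be a random point configuration in $\mathbb R^d$ with spacing of order one, and let $\mu$ be a deterministic measure describing its density. For a kernel $f$, put
$$\mathsf X(f)=\sum_{x\in\mathsf X}f(x),\qquad \overline{\mathsf X}(f)=\mathsf X(f)-\mu(f).$$
For a Coulomb gas, $\mu$ is the neutralising background and $\overline{\mathsf X}(\Omega):=\overline{\mathsf X}(1_\Omega)$ is the charge of the region $\Omega$. We study its law when $\Omega$ is large, for instance the ball $B_R=B(0,R)$. Throughout, $Z$ is a standard Gaussian variable independent of everything else.

### 1.1 Hyperuniformity

For independent points, $\overline{\mathsf X}(B_R)$ is nearly Gaussian with variance of order $R^d$. Martin and Yalcin [MY] showed that, in a Coulomb system whose correlations of all orders cluster fast enough, the charge is still Gaussian but its variance has the surface order $R^{d-1}$. This is now called class I hyperuniformity [LR1]. Clustering is hard to establish. Moreover, it is not expected at all temperatures, since simulations of the planar gas indicate freezing near $\beta=140$ [Lew].

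For $\beta=2$ the planar gas is determinantal, and central and local limit theorems follow from that structure [CL, FL]. For general $\beta$, Gaussian limits are known for smooth kernels [LS, BBNY, S1], but those results do not cover indicators. Leblé [Le1] proved that the number variance is $O(R^2(\log R)^{-0.6})$.

Our starting point is the work of Lachièze-Rey [LR2], who transferred variance bounds from smooth kernels to indicators. He obtained $O(R)$ for planar limit points and $O(R^2\log R)$ for stationary limit points in dimension three. For the planar gas of $N$ particles, his bound holds on average over the centre, at scales $R\le N^b$ with $b<1/8$.

These bounds leave the law of the charge open. The usual central limit theorems for counts of hyperuniform processes assume integrable truncated correlations; see [KY, JS] and [LR1, Section 2.5]. The existence of a fluid phase is the subject of the recent preprint [BL]. Our arguments do not use it, and apply equally to all phases.

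### 1.2 The transfer principle

As in [LR2], suppose that smooth statistics at scale $r$ have variance $O(r^{d-\alpha})$, here with $\alpha>1$. We add one qualitative condition: the configuration outside a large ball does not help to predict density variations near its centre. No rate is required. Theorem 2.1 says that the charge of a large set, in most positions, is then Gaussian given its empirical variance over nearby translates. The system need not be stationary, and the set may be comparable in size to the whole system. Theorem 2.2 is the infinite volume counterpart.

### 1.3 Application to Coulomb gases

The main results are Theorems 3.1 and 3.2. For every $\beta>0$ and every limit point $\mathsf P$ of the planar gas, with intensity $\rho$, we prove that
$$\frac{\mathsf P(B_R)-\rho\pi R^2}{\sqrt R}\ \xrightarrow{\ \rm law\ }\ \sigma Z,\qquad d_{TV}\Big(\mathsf P(B_R),\ \big\lfloor\rho\pi R^2+\sigma\sqrt R\,Z\big\rfloor\Big)\longrightarrow0 .$$
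Here $d_{TV}$ is the total variation distance between laws, and $\sigma>0$ is translation invariant, hence constant if $\mathsf P$ is ergodic. For $N$ particles, the corresponding statement holds up to macroscopic sets, whose charge has order $N^{1/4}$. To our knowledge, no limit law for these counts was available at arbitrary temperature.

The results have three limitations.

- We do not show that $\sigma$ is deterministic. This should fail if distinct phases coexist.
- For the confined gas, a vanishing fraction of positions is excluded.
- In dimension three, where crystals are expected, we treat stationary limit points and centre the count at its conditional mean given the tail.

### 1.4 Proof ideas and plan

As in [LR2], we separate frequencies. The bound on smooth statistics makes very low frequencies negligible. On the others, the Fourier transform of $R^{-(d-1)/2}1_{B_R}$ is bounded. We may therefore replace the local charge by any field that is close to it in $L^2$ at each point, whatever the correlations of the error. We choose a conditionally centred field and apply Stein's method, as in [Bo, CJ]. Limit theorems without mixing rates are also known for Fourier coefficients [PW, Bj]. To handle a random variance, we show that the charges of nearby translates have an asymptotically rotation invariant joint law.

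Three properties of the Coulomb gas are then needed.

- **Bounds on smooth statistics.** We obtain them by moving one particle and using subharmonicity, in the spirit of Thoma [T1, T2].
- **Loss of positional memory.** This is a Mermin–Wagner argument [Me, FP], with localised translations as used by Leblé [Le1, Le2].
- **Insensitivity of the law of the count to small shifts.** Following the strategy of Dobrushin and Tirozzi [DT], we extract independent variables by conditioning. This is possible because dipole interactions are summable along a hypersurface.

Section 2 states the transfer principle. Section 3 treats Coulomb gases. Section 4 proves the results of Section 2 and does not use Section 3.

## 2. Transfer principle for particle systems

Let $d\ge2$. Write $\tau_xf=f(\cdot-x)$, $f_r=f(\cdot/r)$ and $\hat f(\xi)=\int e^{-i\xi\cdot x}f(x)\,dx$. The norm of $L^p(\mathbf P)$ is $\|\cdot\|_p$. Fix a radial probability density $\chi\in C_c^\infty(B_1)$, and put $\chi^t=t^{-d}\chi_t$.

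Call a non-empty bounded open set $K$ *regular* if it is convex or has $C^2$ boundary. By [BHI], such a set satisfies
$$\int_{SO(d)}|\widehat{1_K}(\theta\xi)|^2\,d\theta\le C\min(1,|\xi|^{-d-1}).\tag{2.1}$$
Its boundary is Lipschitz. Hence, for $M,R,t\ge1$ and all $x$,
$$\big|\{y\in B(x,t):\operatorname{dist}(y,R\,\partial K)\le M\}\big|\le C_M\min(t,R)^{d-1}.\tag{2.2}$$

### 2.1 Finite systems

Let $R=R_N\to\infty$. Let $\mathsf X=\mathsf X_N$ be a point process on $B_R$, and let $\mu=\mu_N$ have a density bounded uniformly in $N$. Denote by $\mathscr G_{x,L}$ the $\sigma$-field generated by $\mathsf X$ on $B_R\setminus B(x,L)$. Consider the following assumptions.

**(A1)** The variables $\mathsf X_N(B(x,1))^2$, for $N\ge1$ and $B(x,1)\subset B_R$, are uniformly integrable.

**(A2)** There are $\alpha>1$, $k$ and $C$ such that, for $f\in C_c^\infty(B_1)$, $r\ge1$ and $B(x,r)\subset B_R$,
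$$\mathbf E\big[\overline{\mathsf X}(\tau_xf_r)^2\big]\le C\|f\|_{C^k}^2\,r^{d-\alpha}.$$

**(A3)** For each $f\in C_c^\infty(\mathbb R^d)$ with $\int f=0$,
$$\lim_{L\to\infty}\limsup_{N\to\infty}\ \sup_{x:\,B(x,L)\subset B_R}\big\|\mathbf E[\overline{\mathsf X}(\tau_xf)\mid\mathscr G_{x,L}]\big\|_1=0 .$$

Choose any $\ell=\ell_N\to\infty$ with $\ell=o(R)$. The *empirical variance* of the charge around a set $\Omega$ is
$$s(\Omega)^2=\frac1{|B_\ell|}\int_{B_\ell}\overline{\mathsf X}(\Omega+h)^2\,dh.\tag{2.3}$$

**Theorem 2.1.** Assume (A1)–(A3). Let $K\subset B_{1-4a}$ be regular, with $a>0$. Let $(U,\Theta)$ be uniform on $B_{aR}\times SO(d)$ and independent of $\mathsf X$. Put
$$\Omega=U+R\Theta K,\qquad D=R^{-(d-1)/2}\,\overline{\mathsf X}(\Omega),\qquad \hat\sigma=R^{-(d-1)/2}s(\Omega).$$
Then $\mathbf E[D^2+\hat\sigma^2]=O(1)$. For every bounded continuous $\varphi$ on $\mathbb R^2$,
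$$\mathbf E\big[\varphi(D,\hat\sigma)-\varphi(\hat\sigma Z,\hat\sigma)\mid U,\Theta\big]\longrightarrow0\quad\text{in probability.}$$

### 2.2 Infinite systems

Let $\mathsf P$ be a stationary, locally square integrable point process. Its spectral measure $\mathsf S$ is defined by $\operatorname{Var}\mathsf P(f)=\int|\hat f|^2d\mathsf S$, and satisfies $\mathsf S(B_t)\le Ct^d$ for $t\ge1$. Its tail $\sigma$-field is $\mathscr T=\bigcap_L\sigma(\mathsf P|_{B_L^c})$.

**Theorem 2.2.** Assume that
$$\int_{\mathbb R^d}|\xi|^{-d-1}\,\mathsf S(d\xi)<\infty.\tag{2.4}$$
Then $R^{1-d}\operatorname{Var}(\mathsf P(B_R)\mid\mathscr T)$ converges in $L^1$ to a translation invariant variable $\sigma^2$. The conditional law given $\mathscr T$ of
$$R^{-(d-1)/2}\big(\mathsf P(B_R)-\mathbf E[\mathsf P(B_R)\mid\mathscr T]\big)$$
converges weakly, in probability, to $\mathcal N(0,\sigma^2)$.

## 3. Application to Coulomb gases

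Let $d\in\{2,3\}$, $\beta>0$ and $\lambda=N^{1/d}$. Put $\mathsf g(x)=-\log|x|$ if $d=2$ and $\mathsf g(x)=|x|^{-1}$ if $d=3$, so that $-\Delta\mathsf g=c_d\delta_0$. The gas $\mathsf X=\mathsf X_N$ has $N$ particles, with density proportional to $e^{-\beta H}$, where
$$H=\sum_{i<j}\mathsf g_N(x_i-x_j)+\sum_iV_N(x_i).$$
We treat two models together.

**Confined gas.** Here $\mathsf g_N=\mathsf g$ and $V_N=\lambda^2V(\cdot/\lambda)$. We assume that $V\in C^3(\mathbb R^d)$, that $\sup\Delta V<\infty$, and that $V(x)/\log|x|\to\infty$ at infinity. By Frostman's theorem [S2, Chapter 2], there are a compactly supported probability measure $\mu_V$ and a constant $c_V$ such that
$$\zeta=\mathsf g*\mu_V+V-c_V$$
is non-negative a.e. and vanishes a.e. on the support of $\mu_V$. Put $\mu=N\mu_V(\cdot/\lambda)$. Fix a closed ball $\Sigma_0$ in the interior of that support, on which $\Delta V>0$. Near $\lambda\Sigma_0$, the density of $\mu$ is $c_d^{-1}(\Delta V)(\cdot/\lambda)$.

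**Periodic gas.** The particles live on $\mathbb R^d/\lambda\mathbb Z^d$, and $\mathsf X$ is their periodic lift. Here $V_N=0$, $\mu$ is Lebesgue measure, and $-\Delta\mathsf g_N=c_d(\delta_0-1/N)$ on the torus. We normalise $\mathsf g_N-\mathsf g$ to vanish at $0$. By scaling, $\mathsf g_N-\mathsf g$ is uniformly bounded on $[-\lambda/2,\lambda/2]^d$ and tends to $0$ locally with all its derivatives. Let $\Sigma_0$ be a closed ball centred at $0$ of radius less than $1/2$.

In both models the bulk is $\Sigma=\lambda\Sigma_0$. Constants may depend on $\beta$, $V$ and $\Sigma_0$, and $N$ is always large. Since $\Sigma_0$ can be slightly enlarged, our estimates also hold within any fixed distance of $\Sigma$.

### 3.1 Infinite volume Coulomb gases

A *limit point* is a subsequential limit in law, for the vague topology, of $\mathsf X_N$ recentred at deterministic points of $\Sigma$. Limit points exist by Lemma 3.3 below. Those of the periodic gas are stationary.

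**Theorem 3.1.** Let $\beta>0$ and let $\mathsf P$ be a limit point.

- **2D.** The process $\mathsf P$ is stationary, with some intensity $\rho>0$. There is a translation invariant variable $\sigma$, with $\sigma>0$ a.s., such that $R^{-1}\operatorname{Var}\mathsf P(B_R)\to\mathbf E\sigma^2<\infty$ and
$$d_{TV}\Big(\mathsf P(B_R),\ \big\lfloor\rho\pi R^2+\sigma\sqrt R\,Z\big\rfloor\Big)\longrightarrow0 .$$
- **3D.** If $\mathsf P$ is stationary, there is a translation invariant variable $\sigma$, with $\sigma>0$ a.s. and $\mathbf E\sigma^2<\infty$, such that
$$d_{TV}\Big(\mathsf P(B_R),\ \big\lfloor\mathbf E[\mathsf P(B_R)\mid\mathscr T]+\sigma RZ\big\rfloor\Big)\longrightarrow0 .$$

In both cases, the distance between the conditional laws given $\mathscr T$ also tends to $0$ in probability.

Stationarity in the plane is due to Leblé [Le2] for a uniform background. It is recovered in our proof.

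### 3.2 Finite Coulomb gases

Let $d=2$, $R=R_N\to\infty$ and $1\ll\ell\ll R$. For a deterministic set $\Omega$, with $s(\Omega)$ as in (2.3), put
$$\mathcal E(\Omega)=\sup_{t}\Big|\mathbf P\big(\overline{\mathsf X}(\Omega)\le t\,s(\Omega)\big)-\mathbf P(Z\le t)\Big|+d_{TV}\Big(\mathsf X(\Omega),\ \big\lfloor\mu(\Omega)+s(\Omega)Z\big\rfloor\Big).$$

**Theorem 3.2.** Let $d=2$ and $\beta>0$.

(i) For the periodic gas, if $R\le c\sqrt N$ with $c<1/2$, then $\mathcal E(B_R)\to0$.

(ii) For either model, let $B(z_N,R)\subset\Sigma$ and let $K\subset B_{1-4a}$ be regular, with $a>0$. Then $\mathcal E(z_N+u+R\theta K)\to0$, uniformly outside a set of positions $(u,\theta)\in B_{aR}\times SO(2)$ whose relative measure tends to $0$.

Moreover, $s(\Omega)/\sqrt R$ is tight in $(0,\infty)$, for $\Omega=B_R$ in (i) and for a uniformly distributed position in (ii).

### 3.3 Smooth statistics

Define the electric potential, its smoothing, and the potential felt by particle $i$:
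$$\phi=V_N+\sum_{j=1}^N\mathsf g_N(\cdot-x_j),\qquad\Phi=\phi*\chi,\qquad\phi_i=\phi-\mathsf g_N(\cdot-x_i).$$
In the bulk, $\Delta\phi=-c_d\overline{\mathsf X}$. Moving particle $i$ to $y$ lowers the energy by
$$v_i(y)=\phi_i(x_i)-\phi_i(y).$$
Exchanging the integration variables $x_i$ and $y$ gives, for every measurable $k\ge0$,
$$\mathbf E\sum_i\int k(x_i,y)\,e^{\beta v_i(y)}dy=\mathbf E\sum_i\int k(y,x_i)\,dy.\tag{3.1}$$
In the periodic case, the sums in (3.1) and in the next two lemmas run over all lifted particles.

**Lemma 3.3.** For $r\ge2$, put $M_i=\log\big(1+\int_{B(x_i,r+2)}e^{\beta v_i}\big)$. Then
$$\sup_{B(x_i,r)}v_i+\int_{B(x_i,r)}|v_i|+\mathsf X(B(x_i,r))\le C_r(1+M_i).\tag{3.2}$$
For every unit ball $B\subset\mathbb R^d$,
$$\mathbf E\sum_{x_i\in B}e^{M_i}\le C_r,\qquad\mathbf E\,e^{c\mathsf X(B)}\le C.\tag{3.3}$$

For the confined gas, the last bound is due to Thoma [T2].

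*Proof.* For a suitable $C$, the function $v=v_i+C|\cdot-x_i|^2$ is subharmonic and vanishes at $x_i$. Its Laplacian has mass $c_d$ at each of the other particles. The sub-mean value inequality on unit balls and Jensen's inequality give $v\le C_r(1+M_i)$ on $\overline B(x_i,r+1)$.

The integral of $v$ over $B(x_i,r)$ is non-negative, so the integral of $|v|$ obeys a bound of the same form. By the Poisson–Jensen formula, the mean of $v$ on $\partial B(x_i,r+1)$ is at least $c_r(\mathsf X(B(x_i,r))-1)$. This proves (3.2).

Let $m=\sup_B\mathbf E\,\mathsf X(B)\le N$, the supremum being over unit balls. By (3.1), $\mathbf E\sum_{x_i\in B}e^{M_i}\le C_rm$. Together with (3.2) for $r=2$, this yields
$$\mathbf E\big[\mathsf X(B)e^{c\mathsf X(B)}\big]\le Cm.$$
By convexity, $me^{cm}\le Cm$. Hence $m\le C$, and (3.3) follows. ∎

Put $b(r)=\log(2+r)$ if $d=2$, and $b(r)=1$ if $d=3$.

**Lemma 3.4.** For $x,y\in\Sigma$, we have $\|\Phi(x)-\Phi(y)\|_2\le Cb(|x-y|)$. If $r\ge1$ and $B(x,r)\subset\Sigma$, then
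$$\|\overline{\mathsf X}(F*\chi)\|_2\le Cb(r)\|\Delta F\|_{L^1},\qquad F\in C_c^\infty(B(x,r)),\tag{3.4}$$
$$\|\overline{\mathsf X}(\tau_xf_r)\|_2\le C\|f\|_{C^2}\,r^{d-2}b(r),\qquad f\in C_c^\infty(B_1).\tag{3.5}$$

For the confined gas, compare (3.5) with the bounds of [S1].

*Proof.* Fix $x\in\Sigma$. We first construct a deterministic function $Q$, with $Q(x)=0$, which has two properties:

(a) $\Phi-Q$ attains its maximum within distance $1$ of a particle;

(b) for each $p$ and all large $N$, $Q(z)\ge p\log(2+|z-x|)-C_p$ on $\mathbb R^d$.

In the periodic case, take $Q(z)=c_d|z-x|^2/(2d)$. Then $\Phi-Q$ tends to $-\infty$ and is harmonic outside $\bigcup_i\overline B(x_i,1)$, so both properties hold.

In the confined case, choose $c_0>0$ such that $\mu*\chi\ge\varpi:=c_01_{B(x,c_0\lambda)}$. Set
$$Q=\big(\lambda^2\zeta(\cdot/\lambda)\big)*\chi+(\mathsf g*\varpi)(x)-\mathsf g*\varpi .$$
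Up to a constant, $\Phi-Q$ is the potential of $\overline{\mathsf X}*\chi+\varpi$. This measure has compact support and positive total mass. Its potential therefore attains its supremum: it tends to $-\infty$ if $d=2$, and to $0$ from above if $d=3$. The measure is non-positive outside $\bigcup_i\overline B(x_i,1)$, so the maximum principle gives (a).

The last two terms of $Q$ add up to at least $c\min(|z-x|,\lambda)^2$. Also $\zeta\ge\log|\cdot|$ near infinity. Hence
$$Q(z)\ge c\lambda^2\log\big(1+|z-x|^2/\lambda^2\big).$$
The right side increases with $\lambda$, which gives (b).

By (a), there are a particle $x_i$ and a point $z\in\overline B(x_i,1)$ with $\Phi(x)\le\Phi(z)-Q(z)$. We have
$$\Phi=\phi_i(x_i)-v_i*\chi+(\mathsf g_N*\chi)(\cdot-x_i).$$
Put $M_i'=\log\big(1+(e^{\beta v_i}*\chi)(y)\big)$. Use (3.2) with $r=2$ at $z$, and Jensen's inequality at $y$. This gives
$$\Phi(z)\le\phi_i(x_i)+C(1+M_i),\qquad\Phi(y)\ge\phi_i(x_i)-M_i'/\beta-Cb(|y-x_i|).$$
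Note that $b(|y-x_i|)\le b(|x-y|)+\log(2+|x_i-x|)$. Taking $p$ large in (b), we obtain
$$\Phi(x)-\Phi(y)\le Cb(|x-y|)+C\log(1+\Xi),\qquad\Xi=\sum_j\frac{e^{M_j}+e^{M_j'}}{(2+|x_j-x|)^{d+1}}.$$
By (3.1) and (3.3), $\mathbf E\,\Xi\le C$. Exchanging $x$ and $y$ proves the first claim.

Bound (3.4) follows from the identity $\overline{\mathsf X}(F*\chi)=-c_d^{-1}\int(\Phi-\Phi(x))\Delta F$. For $F=\tau_xf_r$, we have $|F-F*\chi|\le C\|f\|_{C^2}r^{-2}1_{B(x,r+1)}$, because $\chi$ is radial. Thus (3.3) and (3.4) give (3.5). ∎

### 3.4 Localised translations in the plane

Let $d=2$. For a smooth, compactly supported, divergence-free vector field $\psi$, put
$$\partial_\psi=\sum_i\psi(x_i)\cdot\nabla_{x_i},\qquad W_\psi=\beta\,\partial_\psi H.$$
For fixed $N$, the functions $\partial_\psi H$ and $\partial_{\psi'}\partial_\psi H$ are bounded. The flow of $\psi$ preserves Lebesgue measure. Changing variables along it gives
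$$\mathbf E[\partial_\psi G]=\mathbf E[GW_\psi]\tag{3.6}$$
for bounded $G$ with bounded derivative along the flow. In particular, $\mathbf E[W_\psi W_{\psi'}]=\beta\,\mathbf E[\partial_{\psi'}\partial_\psi H]$.

**Lemma 3.5.** Let $e$ be a unit vector, $r_0\ge1$ and $\varepsilon>0$. There is a field $\psi$ as above, equal to $e$ on $B_{r_0}$, such that
$$\limsup_{N\to\infty}\ \sup_{x\in\Sigma}\mathbf E\big[W_{\tau_x\psi}^2\big]\le\varepsilon .$$

*Proof.* Take $x$ as the origin. All bounds below are uniform in $x$.

*Step 1: removing the far field.* Fix $\psi$ and $\psi'$, and take $\Lambda\ge4$ such that both are supported in $B_{\Lambda/4}$. Let $\eta$ be a smooth cutoff at scale $\Lambda$, equal to $1$ on $B_{2\Lambda}$ and supported in $B_{3\Lambda}$. Put $\nu=\eta\overline{\mathsf X}$ and $h=\phi-\mathsf g*\nu$. The function $h$ is harmonic on $B_{2\Lambda}$. Define the bounded kernel
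$$k(x,y)=\mathcal D_{\psi'}\mathcal D_\psi\,\mathsf g(x-y),\qquad\mathcal D_\psi=\psi(x)\cdot\nabla_x+\psi(y)\cdot\nabla_y .$$
We claim that, as $N\to\infty$ with $\Lambda$ fixed,
$$\partial_{\psi'}\partial_\psi H=\frac12\iint_{x\ne y}k\,d\nu\,d\nu+\mathsf X\big(\psi'\cdot\nabla(\psi\cdot\nabla h)\big)+o(1)\big(1+\mathsf X(B_{3\Lambda})\big)^2.\tag{3.7}$$

Consider first the confined gas. The function $h$ does not depend on the positions of the particles in $B_{\Lambda/4}$. As a function of these positions,
$$H=\frac12\iint_{x\neq y}\mathsf g(x-y)\,d\nu\,d\nu+\sum_{x_i\in B_{\Lambda/4}}h(x_i)+\text{const}.$$
If $\mu$ has constant density on $B_{3\Lambda}$, the flows preserve $\eta\mu$, and (3.7) holds without error. In general the density is $o(1)$-close to a constant in $C^1(B_{3\Lambda})$. Replacing it by that constant changes the one-body potential by $o(1)$ in $C^2$, and changes $\iint k\,d\nu\,d\nu$ by at most the stated error. For the periodic gas, the same computation applies after replacing $\mathsf g_N$ by $\mathsf g$ in the mutual energy of the moving particles and in their contribution to $h$. This proves (3.7).

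On $B_{\Lambda/2}$, harmonicity gives $h=h*\chi*\chi^\Lambda$, so
$$\nabla h=(\Phi-\Phi(0))*\nabla\chi^\Lambda-(\nabla\mathsf g*\chi*\chi^\Lambda)*\nu .$$
By Lemma 3.4, both terms have $L^2(\mathbf P)$ norm $O(b(\Lambda)/\Lambda)$ at each point. Interior estimates extend this bound to $\sup_{B_{\Lambda/4}}(|\nabla h|+|\nabla^2h|)$. The last two terms of (3.7) therefore vanish in $L^1$ when $N\to\infty$ and then $\Lambda\to\infty$.

*Step 2: a bilinear bound.* Let $k_0$ be smooth and supported in a product of balls of radii $s,t\ge1$. Suppose that $|\partial_x^\gamma\partial_y^{\gamma'}k_0|\le C_{\gamma,\gamma'}As^{-|\gamma|}t^{-|\gamma'|}$ for all multi-indices. Then
$$\mathbf E\Big|\iint k_0\,d\overline{\mathsf X}\,d\overline{\mathsf X}\Big|\le CA\,b(s)b(t).\tag{3.8}$$
Indeed, expand the rescaled kernel in a Fourier series and multiply by a cutoff in each variable. The coefficients decay faster than any power. Each product term is bounded by (3.5) and the Cauchy–Schwarz inequality.

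*Step 3: summing over scales.* Let $\psi_1$ be divergence-free, equal to $e$ on $B_1$ and supported in $B_2$. One can take the perpendicular gradient of a cut-off linear function. Put $\psi_r=\psi_1(\cdot/r)$.

First take $\psi=\psi'=\psi_r$ with $r\ge1$. Writing $\delta\psi=\psi(x)-\psi(y)$, we have
$$k=\nabla^2\mathsf g(x-y)[\delta\psi,\delta\psi]+\delta(\psi\cdot\nabla\psi)\cdot\nabla\mathsf g(x-y).$$
This vanishes unless $x$ or $y$ lies in $B_{2r}$. Decompose $k(x,y)\eta(x)\eta(y)$ smoothly according to the dyadic size $s$ of $|x-y|$.

- For $|x-y|\le2$, we have $|k|\le Cr^{-2}$. The contribution is $O(1)$ by (3.3).
- For $1\le s\le10r$, split further into $O(r^2/s^2)$ pieces at scale $s$. Each satisfies (3.8) with $A=r^{-2}$. Their total is $O(b(s)^2/s^2)$.
- For $s>10r$, there are two pieces, at scales $(r,s)$ and $(s,r)$, with $A=1/(rs)$. Their total is $O(b(s)^2/s)$.

These bounds are summable, uniformly in $r$ and $\Lambda$. Hence $\limsup_N\mathbf E[W_{\psi_r}^2]\le C$.

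Next take $\psi=\psi_{r'}$ and $\psi'=\psi_r$, with $r'\ge4r$. Now $k$ is the sum of
$$\nabla^2\mathsf g(x-y)\big[\psi_r(x),\,e-\psi_{r'}(y)\big]$$
and the same expression with $x$ and $y$ exchanged. The displayed term is supported in $\{|x|\le2r,\ |y|\ge r'\}$. Apply (3.8) with $A=s^{-2}$ on each shell $|y|\asymp s$. This gives
$$\limsup_N\big|\mathbf E[W_{\psi_r}W_{\psi_{r'}}]\big|\le C\,b(r')^2/r'^2.$$
The field $\psi=J^{-1}\sum_{j=1}^J\psi_{4^jr_0}$ therefore satisfies $\limsup_N\mathbf E[W_\psi^2]\le C/J$. ∎

### 3.5 Shifting the number of particles

**Lemma 3.6.** Let $d\in\{2,3\}$, let $K$ be regular, and let $\varepsilon>0$. There are $r$ and $C_\varepsilon$ such that the following holds for large $R$ and $N$. Let $\Omega\subset\Sigma$ be an isometric copy of $RK$. Let $\mathscr G$ be generated by the particles at distance more than $r$ from $\partial\Omega$, using the torus distance for the periodic gas. Then, for all $q\in\mathbb Z$,
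$$\mathbf E\sum_{n}\big|\mathbf P(\mathsf X(\Omega)=n\mid\mathscr G)-\mathbf P(\mathsf X(\Omega)=n+q\mid\mathscr G)\big|\le12\varepsilon+C_\varepsilon|q|R^{-(d-1)/2}.\tag{3.9}$$

*Proof.* We may assume $\varepsilon<1$. By (3.5) with $f=\chi$, we can fix $r\ge1$ such that each ball of radius $r$ centred in $\Sigma$ is empty with probability at most $\varepsilon$.

For $T\gg r$, take a maximal $T$-separated family $z_1,\dots,z_m$ in $\partial\Omega$, and consider the cells $Q_j=B(z_j,r)$. Since $\partial K$ is Lipschitz, for $R\ge T$ we have
$$m\ge c(R/T)^{d-1},\qquad\sum_{l\ne j}|z_j-z_l|^{-d}\le CT^{-d},\qquad\min\big(|Q_j\cap\Omega|,|Q_j\setminus\Omega|\big)\ge c.$$

In each non-empty cell, mark the particle with the smallest label, and call its position $y_j$. Condition on the labels present in each cell and on the positions of all unmarked particles. On $Q_j\times Q_l$,
$$\mathsf g_N(y_j-y_l)-\mathsf g_N(y_j-z_l)-\mathsf g_N(z_j-y_l)+\mathsf g_N(z_j-z_l)=O\big(r^2|z_j-z_l|^{-d}\big).$$
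The conditional density of the marked particles is therefore proportional to
$$\prod_jp_j(y_j)\prod_{j<l}\big(1+f_{jl}(y_j,y_l)\big),\qquad0\le f_{jl}\le Cr^2|z_j-z_l|^{-d},$$
where $p_j$ is a probability density on $Q_j$. Fix $T$ so large that $\sum_l\sup f_{jl}\le\varepsilon$ for every $j$.

As in the Edwards–Sokal coupling [ES], given the positions, open the edges $jl$ independently with probabilities $f_{jl}/(1+f_{jl})$. Each cell meets an open edge with probability at most $\varepsilon$. Condition also on the edges and on the non-isolated marked particles. The isolated marked particles are then independent, with densities $p_j$.

Let $i$ be the label of $y_j$. Up to a factor $e^{\pm\varepsilon}$, the density $p_j$ is the normalisation of $e^{\beta v_i}1_{Q_j}$. Apply (3.2) with radius $2r$, and Jensen's inequality. Both $Q_j\cap\Omega$ and $Q_j\setminus\Omega$ have $p_j$-mass at least $e^{-C_r(1+M_i)}$. By (3.3), there is $\delta>0$ such that the event that $Q_j$ is non-empty and one of these masses is below $\delta$ has probability at most $\varepsilon$.

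By Markov's inequality, with probability at least $1-6\varepsilon$, at least $m/2$ cells are non-empty and isolated and have both masses at least $\delta$. On this event, $\mathsf X(\Omega)$ is conditionally a constant plus a sum of independent Bernoulli variables, with variance at least $\delta m/4$. Such a sum is unimodal, and its largest atom is at most $C(\delta m)^{-1/2}$. A unit shift thus changes its law by at most $C(\delta m)^{-1/2}$ in $\ell^1$. Our conditioning contains $\mathscr G$, so (3.9) follows. ∎

### 3.6 Proofs of Theorems 3.1 and 3.2

**The assumptions of Theorem 2.1 for $d=2$.** Bound (3.3) gives (A1), and (3.5) gives (A2) with $\alpha=3/2$.

A function $f\in C_c^\infty$ with zero integral can be written $\partial_1f^{(1)}+\partial_2f^{(2)}$, with $f^{(1)},f^{(2)}\in C_c^\infty$. For (A3), it is thus enough to consider $f=e\cdot\nabla F$ with $F\in C_c^\infty$. Choose $\psi$ from Lemma 3.5, equal to $e$ on the support of $F$, and choose $L$ such that $\psi$ is supported in $B_L$. If $|G|\le1$ and $G$ is unchanged by moving particles within $B(x,L)$, then (3.6) gives
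$$\big|\mathbf E[G\,\mathsf X(\tau_xf)]\big|=\big|\mathbf E[G\,\mathsf X(\tau_xF)\,W_{\tau_x\psi}]\big|\le C_F\sqrt\varepsilon+o(1).\tag{3.10}$$
Also $\mu(\tau_xf)\to0$ uniformly in $x\in\Sigma$. This proves (A3).

**Limit points.** Let $d=2$, and let $G$ be a smooth compactly supported function of finitely many smooth local statistics. Apply (3.6) to translates of $G$, with the field of Lemma 3.5. It shows that $\frac{d}{dt}\mathbf E\,G(\mathsf X+te)\to0$, locally uniformly in $t$. Hence $\mathsf P$ is stationary.

In (3.10), take $G$ to be a continuous function of finitely many statistics with continuous kernels compactly supported outside $\overline B_L$. Passing to the limit gives $\mathbf E[\mathsf P(f)\mid\mathscr T]=0$ whenever $\int f=0$. Along a further subsequence, the density of $\mu$ at the recentring point tends to some $\rho>0$. By (3.5), $\mathsf P(\chi^t)\to\rho$ in $L^2$ as $t\to\infty$. Consequently $\mathbf E[\mathsf P\mid\mathscr T]$ is $\rho$ times Lebesgue measure, and
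$$\mathbf E[\mathsf P(B_R)\mid\mathscr T]=\rho\pi R^2 .$$

We now check (2.4) in both dimensions. By (3.3), the bounds (3.4) and (3.5) pass to the limit. Since $\hat\chi\ge1/2$ on $B_1$, bound (3.5) gives $\mathsf S(B_{1/r})\le Cr^{-4}b(r)^2$. This proves (2.4) for $d=2$, and $\mathsf S(\{0\})=0$ for $d=3$.

For $d=3$, apply (3.4) to $F=\mathsf g*(\chi-\chi^t)$, which has compact support by Newton's theorem. We obtain
$$\int|\xi|^{-4}\big(\hat\chi(\xi)-\hat\chi(t\xi)\big)^2\hat\chi(\xi)^2\,\mathsf S(d\xi)\le C.$$
Fatou's lemma, as $t\to\infty$, gives (2.4). Theorem 2.2 therefore applies in both dimensions.

Finally, test (3.9) against bounded continuous functions of $\mathsf X(B_R)$ and of finitely many statistics supported outside $B_{2R}$. Since $\mathsf P(\partial B_R)=0$ a.s., it passes to the limit. Thus (3.9) holds for $\mathsf P(B_R)$, with $\mathscr T$ in place of $\mathscr G$.

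**Positivity of the variance and the local limit.** We treat both settings together. For finite systems, let $\mathscr H=\sigma(U,\Theta)$, and take $D,\hat\sigma$ from Theorem 2.1. For limit points, let $\mathscr H=\mathscr T$ and $\hat\sigma=\sigma$, and let $D$ be the normalised count of Theorem 2.2. In both cases $D$ and $\hat\sigma$ are bounded in $L^2$, and for bounded continuous $\varphi$,
$$\mathbf E[\varphi(D)-\varphi(\hat\sigma Z)\mid\mathscr H]\to0\quad\text{in probability}.\tag{3.11}$$

Let $\upsilon$ be an independent uniform variable on $[0,1)$. Let $p$ be the conditional density of $D+R^{-(d-1)/2}\upsilon$ given $\mathscr H$. Write $\gamma_t$ for the centred Gaussian law of variance $t$, identified with its density when $t>0$. By (3.9),
$$\limsup\mathbf E\|p-\tau_yp\|_{L^1}\le12\varepsilon+C_\varepsilon|y|,$$
and hence
$$\lim_{t\to0}\limsup\mathbf E\|p-p*\gamma_t\|_{L^1}=0.\tag{3.12}$$

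Since $p*\gamma_t\le t^{-1/2}$, it follows that $\lim_{y\downarrow0}\limsup\mathbf P(|D|\le y)=0$. By (3.11), the same holds for $\hat\sigma$. Thus $\hat\sigma$ is tight in $(0,\infty)$, and
$$\lim_{t\to0}\limsup\mathbf E\,d_{TV}(\gamma_{\hat\sigma^2+t},\gamma_{\hat\sigma^2})=0.\tag{3.13}$$

For fixed $t$ and $y$, (3.11) shows that $p*\gamma_t(y)-\mathbf E[\gamma_{\hat\sigma^2+t}(y)\mid\mathscr H]\to0$ in probability. These densities are bounded, and their second moments are bounded in mean. The convergence therefore holds in $L^1(dy\otimes d\mathbf P)$.

Combining this with (3.12) and (3.13), the conditional laws of $D+R^{-(d-1)/2}\upsilon$ and of $\hat\sigma Z$ are at total variation distance tending to $0$ in mean. Undoing the normalisation and taking integer parts gives all the total variation claims. This completes the proof of Theorem 3.1.

As $\hat\sigma$ is tight in $(0,\infty)$, Theorem 2.1 also applies to bounded continuous functions of $D/\hat\sigma$. This controls the first term of $\mathcal E$ and proves Theorem 3.2(ii). For (i), choose $c<c'<1/2$, and apply (ii) at scale $Rc'/c$ with $K=B_{c/c'}$. By translation invariance, $\mathcal E$ does not depend on the position of the disk. ∎

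## 4. Spectral measure and proof of the transfer principle

We begin with a reduction of Theorem 2.1. Suppose that its limit statement fails. Along a subsequence, the conditional expectation then has a fixed sign and stays away from $0$ on a set of positions of relative measure bounded below. We may condition $(U,\Theta)$ on this set. It is therefore enough to prove the following claim.

*If $(U,\Theta)$ is independent of $\mathsf X$ and has a uniformly bounded density with respect to the uniform law, then $(D,\hat\sigma)$ is bounded in $L^2$, and all its subsequential limits have the form $(\sigma Z,\sigma)$.*

Let $h_0=0$, and let $h_1,h_2,\dots$ be independent and uniform on $B_\ell$. Put
$$\varepsilon_R=R^{-(d-1)/2},\qquad\Omega_j=\Omega+h_j,\qquad D_j=\varepsilon_R\overline{\mathsf X}(\Omega_j).$$
For large $N$, any fixed neighbourhood of $\Omega_j$ lies in $B'=B_{(1-2a)R}$.

For a kernel $w$, write $w_j(x)=w(\Theta^{-1}(x-U-h_j))$. Let $\nu$ be a finite signed measure that depends only on $\mathsf X$. Plancherel's identity in the variable $U$ gives
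$$\mathbf E\big[\nu(w_j)^2\big]\le CR^{-d}\int\Big(\int_{SO(d)}|\hat w(\theta\xi)|^2d\theta\Big)\,\mathbf E|\hat\nu(\xi)|^2\,d\xi.\tag{4.1}$$

### 4.1 Spectral measure

Let $\eta$ be a smooth cutoff at scale $R$, equal to $1$ on $B'$ and supported in $B_{(1-a)R}$. Define
$$\mathsf S_N(d\xi)=R^{-d}\,\mathbf E\big|\widehat{\eta\overline{\mathsf X}}(\xi)\big|^2d\xi .$$

**Lemma 4.1.** We have $\mathsf S_N(B_t)\le Ct^{d+\alpha}$ for $2/(aR)\le t\le1$, and $\mathsf S_N(B_t)\le Ct^d$ for $t\ge1$.

*Proof.* Let $r=1/t\in[1,aR/2]$. Since $\hat\chi\ge1/2$ on $B_1$,
$$\mathsf S_N(B_t)\le CR^{-d}r^{-2d}\int\mathbf E\big[\overline{\mathsf X}(\eta\,\tau_x\chi_r)^2\big]dx .$$
The integrand vanishes unless $B(x,r)\subset B_R$. It is $O(r^{d-\alpha})$ by (A2), because $\eta\,\tau_x\chi_r=\tau_xf_r$ with $\|f\|_{C^k}\le C$. This gives the first bound.

For the second, use the kernel $e^{i\xi_0\cdot x}\chi(x)$ and (A1) in the same computation. It gives $\mathsf S_N(B(\xi_0,1))\le C$ for every $\xi_0$. ∎

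For $n\ge1$, define a radial function $\kappa\in C_c^\infty(B_M)$, with $M=dn+1$, by
$$\hat\kappa(\xi)=\hat\chi(\xi/n)\big(1-\hat\chi(n\xi)\big)^d .$$
Put
$$w=\varepsilon_R1_{RK}*\kappa,\qquad Y(x)=\overline{\mathsf X}(\tau_x\kappa).$$
By (4.1) and (2.1),
$$\mathbf E\Big(D_j-\int w_jY\Big)^2\le C\int\min(R^{d+1},|\xi|^{-d-1})\,(1-\hat\kappa^2)^2\,d\mathsf S_N.\tag{4.2}$$
By Lemma 4.1, the ball $B_{2/(aR)}$ contributes $O(R^{1-\alpha})$. A dyadic shell $|\xi|\asymp t$ outside it contributes $O(\min(t^{\alpha-1},t^{-1}))$. These bounds are uniform in $n$, and $\hat\kappa\to1$ uniformly on each shell as $n\to\infty$. Hence the $\limsup_N$ of (4.2) tends to $0$ as $n\to\infty$.

The same estimate with $\kappa=0$ gives $\mathbf ED_j^2\le C$. In particular, $\mathbf E\hat\sigma^2=\mathbf ED_1^2\le C$.

Now fix $n$. Since $\int\kappa=0$, the function $w$ is supported within distance $M$ of $R\,\partial K$. By (2.2),
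$$|w|+|\nabla w|\le C_n\varepsilon_R,\qquad\|w\|_{L^1}\le C_n\varepsilon_R^{-1}.\tag{4.3}$$
The function $\hat\kappa(\xi)^2|\xi|^{-d-1}$ is bounded. Thus (4.1) and (2.1) give, for any random field $A$ that depends only on $\mathsf X$,
$$\Big\|\int w_jA\Big\|_2\le C_n\sup_{x\in B'}\|A(x)\|_2.\tag{4.4}$$
No assumption on the correlations of $A$ is involved.

### 4.2 A Stein identity

Fix $m$, and write $\mathbf D=(D_0,\dots,D_m)$.

**Proposition 4.2.** Let $\delta\in(0,1)$. There are a random vector $\mathbf D'$ and a random variable $\Gamma$, with $\limsup_N\|D_j-D_j'\|_2\le\delta$ and $|\Gamma|\le C_\delta$, such that
$$\limsup_N\big|\mathbf E[D_j\varphi(\mathbf D)]-\mathbf E[\Gamma\,\partial_j\varphi(\mathbf D')]\big|\le C_m\delta\,\big(|\varphi(0)|+\|\nabla\varphi\|_\infty\big)$$
for all $j\le m$ and all $\varphi\in C^2$ with bounded first and second derivatives. The variable $\Gamma$ does not depend on $j$.

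*Proof.* *Step 1: conditional centring.* Let $Y'$ be the truncation of $Y$ to $[-T,T]$, and put
$$F(x)=Y'(x)-\mathbf E[Y'(x)\mid\mathscr G_{x,L}],\qquad D_j'=\int w_jY',\qquad D_j''=\int w_jF.$$
A jointly measurable version of $F$, valid for a.e. $x$, is obtained by treating $x$ as an additional random variable and conditioning on it.

By (A1), $Y-Y'$ is uniformly small in $L^2$ for large $T$, and the convergence in (A3) also holds in $L^2$. Choose $n$ using (4.2), then $T$, then $L$. By (4.4), we can ensure that
$$\limsup_N\big(\|D_j-D_j'\|_2+\|D_j-D_j''\|_2\big)\le\delta.\tag{4.5}$$
In Steps 2–4, constants may depend on these choices.

*Step 2: Taylor expansion.* Put $L'=L+M$ and
$$I_k(x)=\int_{B(x,L')}w_kY'=O(\varepsilon_R).$$
Given $U$, $\Theta$ and the $h_k$, the vector $\mathbf D'-\mathbf I(x)$ is $\mathscr G_{x,L}$-measurable. Hence
$$\mathbf E\big[w_j(x)F(x)\,\varphi(\mathbf D'-\mathbf I(x))\big]=0.$$
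Expand $\varphi$ around $\mathbf D'$ and integrate in $x$. By (4.3),
$$\mathbf E[D_j''\varphi(\mathbf D')]=\sum_k\mathbf E[\Gamma_{jk}\,\partial_k\varphi(\mathbf D')]+O(\varepsilon_R),\tag{4.6}$$
where
$$\Gamma_{jk}=\int_{B_{L'}}\int w_j(x)\,w_k(x+z)\,A_z(x)\,dx\,dz,\qquad A_z(x)=F(x)Y'(x+z).$$
Both $A_z$ and $\Gamma_{jk}$ are uniformly bounded.

*Step 3: off-diagonal terms.* Let $j\ne k$. Then $|\Gamma_{jk}|$ is at most $CR^{1-d}$ times the volume of the set of points within distance $M+L'$ of both $\partial\Omega_j$ and $\partial\Omega_k$. At least one of $h_j,h_k$ is uniform on $B_\ell$. Averaging over it and using (2.2) gives $\mathbf E|\Gamma_{jk}|\le C/\ell\to0$.

*Step 4: diagonal terms.* Put $m_z(x)=w(x)w(x+z)$ and
$$\omega_R(\xi)=\int_{SO(d)}\sup_{|z|\le L'}|\widehat{m_z}(\theta\xi)|^2\,d\theta\le C .$$
We claim that
$$\omega_R(\xi)\to0\quad\text{when }R\to\infty\text{ and }R|\xi|\to\infty.\tag{4.7}$$
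By (4.3), the map $z\mapsto m_z$ is uniformly Lipschitz into $L^1$. Using a finite net, it suffices to treat a fixed $z$. We have
$$\int|\widehat{m_z}(\theta\xi)|^2d\theta=\iint m_z(x)\,m_z(y)\,\mathsf j\big(|\xi||x-y|\big)\,dx\,dy,$$
where $\mathsf j$ is the radial Fourier transform of the uniform law on the unit sphere. It vanishes at infinity because $d\ge2$. For fixed $t>0$, the pairs with $|x-y|\le tR$ contribute $O(t^{d-1})$ by (2.2). The other pairs contribute $o(1)$. Letting $t\to0$ proves (4.7).

Now $w_j(x)w_j(x+z)=m_{\Theta^{-1}z}\big(\Theta^{-1}(x-U-h_j)\big)$. Apply Plancherel's identity in $U$ for each $z$, as in (4.1), with $\nu=A_z1_{B'}\,dx$. The difference between the indices $j$ and $0$ produces a factor $|e^{i\xi\cdot h_j}-1|^2$. Therefore
$$\mathbf E(\Gamma_{jj}-\Gamma_{00})^2\le C\sup_\xi\ \min(1,\ell|\xi|)^2\,\omega_R(\xi).$$
For $|\xi|\le(\ell R)^{-1/2}$, the first factor is at most $\ell/R$. For larger $|\xi|$, (4.7) applies. The right side thus tends to $0$.

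Take $\Gamma=\Gamma_{00}$. The proposition follows from (4.5), (4.6) and the $L^2$ bound on $\mathbf D$. ∎

### 4.3 Proof of Theorem 2.1

Let $(\xi_j)_{j\ge0}$ be a subsequential limit in law of $(D_j)_{j\ge0}$, and let $G\in C_c^\infty(\mathbb R^{m+1})$. Apply Proposition 4.2 with index $j$ and $\varphi=\partial_kG$, then with index $k$ and $\varphi=\partial_jG$. The terms containing $\Gamma$ are equal. Subtracting and letting $\delta\to0$ gives
$$\mathbf E\big[\xi_j\,\partial_kG(\xi_0,\dots,\xi_m)-\xi_k\,\partial_jG(\xi_0,\dots,\xi_m)\big]=0 .$$
The law of $(\xi_0,\dots,\xi_m)$ is therefore rotation invariant for every $m$. An infinite sequence with this property is a scale mixture of i.i.d. Gaussian sequences [Ki]. That is, $\xi_j=\sigma Z_j$, where the $Z_j$ are i.i.d. standard Gaussians independent of $\sigma\ge0$.

It remains to identify $\sigma$ with the limit of $\hat\sigma$. Take a smooth $\vartheta:\mathbb R\to[0,1]$ that vanishes on $[-1,1]$ and equals $1$ outside $[-2,2]$. Apply Proposition 4.2 to $\varphi(x)=x_1\vartheta(x_1/t)$, whose gradient is bounded independently of $t$. This gives
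$$\limsup_N\mathbf E\big[D_1^2\,1_{|D_1|>2t}\big]\le C\delta+C_\delta t^{-2}.$$
The left side thus tends to $0$ as $t\to\infty$.

Given $(\mathsf X,U,\Theta)$, the variables $D_1^2,D_2^2,\dots$ are i.i.d. with mean $\hat\sigma^2$. Truncation and Chebyshev's inequality now yield
$$\lim_{m\to\infty}\limsup_N\mathbf E\Big|\frac1m\sum_{j=1}^mD_j^2-\hat\sigma^2\Big|=0 .$$
Since $m^{-1}\sum_{j=1}^m\xi_j^2\to\sigma^2$ a.s., the pair $(D_0,\hat\sigma)$ converges in law to $(\sigma Z_0,\sigma)$ along the subsequence. ∎

### 4.4 Proof of Theorem 2.2

We repeat the argument with $K=B_1$, $U=0$, $\Theta=\mathrm{Id}$ and $m=0$, taking
$$\overline{\mathsf X}=\mathsf P-\mathbf E[\mathsf P\mid\mathscr T],\qquad\mathscr G_{x,L}=\sigma(\mathsf P|_{B(x,L)^c})\supset\mathscr T .$$
Define $Y$, $Y'$ and $F$ at the origin, and extend them by translation to stationary fields. Invariant variables are $\mathscr T$-measurable up to null sets: approximate an invariant event by local events and translate these to infinity.

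We first check (4.5). We have $\mathbf E[\overline{\mathsf X}(f)^2]\le\int|\hat f|^2d\mathsf S$. Thus (4.2) holds with $\mathsf S$ in place of $\mathsf S_N$, and its right side is small for large $n$ by (2.4). The spectral theorem gives (4.4) for stationary fields, because $\hat w$ is bounded uniformly in $R$. Finally, $\mathbf E[Y(0)\mid\mathscr G_{0,L}]\to0$ in $L^2$ by reverse martingale convergence. So (4.5) holds.

Step 2 of Proposition 4.2 is valid conditionally on $\mathscr T$, and gives
$$\mathbf E[D''\varphi(D')\mid\mathscr T]=\mathbf E[\Gamma\varphi'(D')\mid\mathscr T]+O(\varepsilon_R),\qquad\Gamma=\int_{B_{L'}}\int m_z(x)A_z(x)\,dx\,dz.\tag{4.8}$$
Since $w$ is radial, $|\widehat{m_z}(\xi)|^2\le\omega_R(\xi)\to0$ for $\xi\ne0$. At the origin, the asymptotics of Bessel functions and the Riemann–Lebesgue lemma give
$$\widehat{m_z}(0)=(2\pi)^{-d}\int e^{i\xi\cdot z}|\hat w|^2d\xi\ \longrightarrow\ \frac1\pi\int e^{i\xi\cdot z}\,\hat\kappa(\xi)^2|\xi|^{-d-1}d\xi .$$
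By the spectral theorem, $\int m_zA_z$ converges in $L^2$ to a multiple of the projection of $A_z(0)$ on the invariant variables. Hence $\Gamma$ converges in $L^2$ to a bounded invariant variable $\Gamma^\delta$.

Taking $\varphi(x)=x$ in (4.8) gives
$$\limsup_{R\to\infty}\big\|\mathbf E[D^2\mid\mathscr T]-\Gamma^\delta\big\|_1\le C\delta .$$
As $\delta$ is arbitrary, $\mathbf E[D^2\mid\mathscr T]$ converges in $L^1$ to a variable $\sigma^2$. It satisfies $\|\sigma^2-\Gamma^\delta\|_1\le C\delta$, so it is invariant.

Finally, let $\Psi_R(t)=\mathbf E[e^{itD}\mid\mathscr T]$. Take $\varphi(x)=e^{itx}$ in (4.8), and let $R\to\infty$ and then $\delta\to0$. This shows that $\Psi_R'(t)+t\sigma^2\Psi_R(t)\to0$ in $L^1$ for each $t$. Its $L^1$ norm is at most $C(1+|t|)$. By dominated convergence,
$$\Psi_R(t)-e^{-\sigma^2t^2/2}=\int_0^te^{-\sigma^2(t^2-s^2)/2}\big(\Psi_R'(s)+s\sigma^2\Psi_R(s)\big)\,ds\ \longrightarrow\ 0$$
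in $L^1$. This is the asserted conditional convergence. ∎

## Bibliography

[BBNY] R. Bauerschmidt, P. Bourgade, M. Nikula, H.-T. Yau. The two-dimensional Coulomb plasma: quasi-free approximation and central limit theorem. *Adv. Theor. Math. Phys.* 23 (2019).

[BHI] L. Brandolini, S. Hofmann, A. Iosevich. Sharp rate of average decay of the Fourier transform of a bounded set. *Geom. Funct. Anal.* 13 (2003).

[Bj] M. Björklund. Completely positive entropy and Fourier central limit theorems for stationary random measures. arXiv:2608.22342.

[BL] J. Boursier, T. Leblé. Existence of a fluid phase for the two-dimensional one-component plasma. arXiv:2611.17174.

[Bo] E. Bolthausen. On the central limit theorem for stationary mixing random fields. *Ann. Probab.* 10 (1982).

[CJ] F. Comets, M. Janžura. A central limit theorem for conditionally centred random fields with an application to Markov fields. *J. Appl. Probab.* 35 (1998).

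[CL] O. Costin, J. L. Lebowitz. Gaussian fluctuation in random matrices. *Phys. Rev. Lett.* 75 (1995).

[DT] R. L. Dobrushin, B. Tirozzi. The central limit theorem and the problem of equivalence of ensembles. *Comm. Math. Phys.* 54 (1977).

[ES] R. G. Edwards, A. D. Sokal. Generalization of the Fortuin–Kasteleyn–Swendsen–Wang representation and Monte Carlo algorithm. *Phys. Rev. D* 38 (1988).

[FL] P. J. Forrester, J. L. Lebowitz. Local central limit theorem for determinantal point processes. *J. Stat. Phys.* 157 (2014).

[FP] J. Fröhlich, C. Pfister. On the absence of spontaneous symmetry breaking and of crystalline ordering in two-dimensional systems. *Comm. Math. Phys.* 81 (1981).

[JS] J. Jalowy, H. Stange. Box-covariances of hyperuniform point processes. arXiv:2506.13661.

[Ki] J. F. C. Kingman. On random sequences with spherical symmetry. *Biometrika* 59 (1972).

[KY] M. Krishnapur, D. Yogeshwaran. Stationary random measures: covariance asymptotics, variance bounds and central limit theorems. arXiv:2411.08848.

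[Le1] T. Leblé. The two-dimensional one-component plasma is hyperuniform. arXiv:2104.05109.

[Le2] T. Leblé. DLR equations, number-rigidity and translation-invariance for infinite-volume limit points of the 2DOCP. arXiv:2410.04958.

[Lew] M. Lewin. Coulomb and Riesz gases: the known and the unknown. *J. Math. Phys.* 63 (2022).

[LR1] R. Lachièze-Rey. Hyperuniform random measures, transport and rigidity. arXiv:2510.18392.

[LR2] R. Lachièze-Rey. From smooth to discontinuous kernels: a variance transfer principle for hyperuniform processes. arXiv:2606.22940.

[LS] T. Leblé, S. Serfaty. Fluctuations of two dimensional Coulomb gases. *Geom. Funct. Anal.* 28 (2018).

[Me] N. D. Mermin. Crystalline order in two dimensions. *Phys. Rev.* 176 (1968).

[MY] Ph. A. Martin, T. Yalcin. The charge fluctuations in classical Coulomb systems. *J. Stat. Phys.* 22 (1980).

[PW] M. Peligrad, W. B. Wu. Central limit theorem for Fourier transforms of stationary processes. *Ann. Probab.* 38 (2010).

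[S1] S. Serfaty. Gaussian fluctuations and free energy expansion for Coulomb gases at any temperature. *Ann. Inst. H. Poincaré Probab. Statist.* 59 (2023).

[S2] S. Serfaty. Lectures on Coulomb and Riesz gases. arXiv:2407.21194.

[T1] E. Thoma. Non-rigidity properties of the Coulomb gas. arXiv:2303.11486.

[T2] E. Thoma. A maximum principle for the Coulomb gas: microscopic density bounds, confinement estimates, and high temperature limits. arXiv:2501.02733.
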